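\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bF}{\mathbf F}
\newcommand{\bM}{\mathbf M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Qd}{Qd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\cone}{cone}

\begin{document}
\title{Free Smooth Actions of $\Qd(p)$ on $S^n\times S^m$}
\author{Claude}
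\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p\geq 5$ we prove that $\Qd(p)=(\Z/p)^2\rtimes SL_2(p)$ acts freely and smoothly on $S^{p^2-2}\times S^{2p^2-2p-1}$. For $p=3$ we obtain a free piecewise linear action on $S^7\times S^{11}$. These are the groups for which the published constructions of free actions on two spheres break down. We build both spheres at once from a pair of classes in connective $K$-theory, and then remove the obstructions to smoothing and to surgery.
\end{abstract}
\maketitle

\section*{Introduction}

A finite group which acts freely on a product of two spheres has rank at most two, by theorems of Conner \cite{conner} and Heller \cite{heller}. Benson and Carlson \cite{bc} proposed the converse, for finite complexes homotopy equivalent to such a product. Adem and Smith \cite{as} showed that it is enough to find a spherical fibration over $BG$ with an effective Euler class. Jackson \cite{jackson} found one for every rank two group which does not $p'$-involve
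$$\Qd(p)=(\Z/p\times\Z/p)\rtimes SL_2(p)$$
for any odd prime $p$.

Smooth actions on the manifold $S^n\times S^m$ are known for all rank two $p$-groups \cite{adu,uy}. Hambleton and \"Unl\"u \cite{hu} used surgery to make the extraspecial group of order $p^3$ and exponent $p$ act freely on $S^{2p-1}\times S^{2p-1}$. That group is the Sylow $p$-subgroup of $\Qd(p)$.

\begin{question}
Let $p$ be an odd prime. Does $\Qd(p)$ act freely and smoothly on a product of two spheres?
\end{question}

The published results on this question are negative. \"Unl\"u \cite{unlu} showed that $\Qd(p)$ has no action with rank one isotropy on a finite complex homotopy equivalent to a sphere. Okay and Yal\c{c}\i n \cite{oy} proved that no spherical fibration over $B\Qd(p)$ has an effective Euler class, a result also announced by Adem and Grodal. They proved as well that $\Qd(p)$ cannot act freely on a finite complex homotopy equivalent to $S^n\times S^n$, and recorded the case of unequal dimensions as open. See \cite{hy} for a recent survey of the related actions on spheres.

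\begin{thma}
Let $p$ be an odd prime. If $p\geq5$, then $\Qd(p)$ acts freely and smoothly on
$$S^{p^2-2}\times S^{2p^2-2p-1}.$$
The group $\Qd(3)$ acts freely and piecewise linearly on $S^7\times S^{11}$.
\end{thma}

The manifolds carry their standard structures, and the actions are trivial on homology. So Jackson's hypothesis is not a necessary condition, even for smooth actions.

Our construction does not start from an action on one sphere. It uses two characteristic classes of the permutation representation of $\Qd(p)$ on the affine plane. The first is non-zero on transvections and the second on translations. Together they generate an ideal of connective $K$-theory which is closed under a divided Adams operation. In our dimensions almost all of the relevant homotopy groups of spheres lie in the image of $J$, so this is enough to produce a homotopy type. The cokernel of $J$ then gives two obstructions to smoothing, and proving that they vanish is the longest part of the argument.

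We take three ideas from \cite{hu}: the algebraic model $C(\theta_1)\otimes C(\theta_2)$, which comes from \cite{bc}, an Euler characteristic argument for its finiteness, and the use of a circle extension $\Gamma$ of the Sylow subgroup, whose cohomology was found by Leary \cite{leary}. The surgery step follows the plan of Madsen, Thomas and Wall \cite{mtw} for space forms.

\begin{rem}
We do not decide whether the action of $\Qd(3)$ can be smoothed. We also make no claim about larger groups containing $\Qd(p)$, such as $PSL_3(p)$.
\end{rem}

\section{An overview of the proof}

Throughout, $G=\Qd(p)$ and
$$q=2p-2,\quad e=\tfrac{p-1}{2},\quad d=e(p+1),\quad n=2d-1,\quad m=pq-1,\quad N=n+m .$$
Note that $d\equiv e$ and $2e\equiv-1 \pmod p$. Cohomology has coefficients in $\F_p$ unless others are shown, and $\eu(A)$ denotes an Euler class.

Let $\ell$ be the $p$-local connective Adams summand, with $\pi_*\ell=\Z_{(p)}[v_1]$. Let $\psi$ be the Adams operation for a generator of $(\Z/p^2)^\times$. There is a map $\vartheta\colon\ell\to\Sigma^q\ell$ with $v_1\vartheta=\psi-1$, whose fibre is the image of $J$ spectrum $j$. We scale $v_1$ so that $\vartheta$ reduces modulo $(p,v_1)$ to the Steenrod operation $\cP^1$. The proof has four steps.
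\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item We find $\Theta_1\in\ell^{n+1}(BG)$ and $\Theta_2\in\ell^{m+1}(BG)$ generating an ideal closed under $\vartheta$ (Section \ref{sec:k}).
\item We realize them by a finite free $G$-complex $X\simeq S^n\times S^m$ (Sections \ref{sec:fin} and \ref{sec:type}).
\item We show that the Spivak fibration of $X/G$ is a vector bundle at $p$, or a $PL$ bundle if $p=3$ (Section \ref{sec:spivak}).
\item We choose a normal invariant with zero surgery obstruction (Section \ref{sec:surgery}).
\end{enumerate}

We use the following standard facts \cite{ravenel,mm,may}. All spaces in them are localized at $p$, and $BSF$ classifies stable oriented spherical fibrations.

\smallskip\noindent\textbf{(F1)} The unit $\mathbb S\to j$ is onto on homotopy groups. In degrees $\leq N$ its fibre has two non-zero homotopy groups. They have order $p$, and are generated by $\beta_1$ in degree $m-1$ and $\alpha_1\beta_1$ in degree $m+q-2$. So in this range the fibre is $\Sigma^{m-1}\bF$, where $\bF$ is the fibre of $\cP^1\colon H\F_p\to\Sigma^qH\F_p$. The groups $\pi_i(S^n)$ and $\pi_i(S^m)$ are stable for $i\leq N$, since $N<p(n+1)-3$.

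\smallskip\noindent\textbf{(F2)} We have $BSF\simeq BJ\times B\Cok J$, $F/O\simeq BSO\times\Cok J$ and $F/PL\simeq BSO$. In degrees $\leq N$ the space $B\Cok J$ agrees with $\Omega^\infty\Sigma^m\bF$. An $\ell$-orientable spherical fibration is a $PL$ bundle, and is the sum of a vector bundle and its component $\xi$ in $B\Cok J$. For any fibration, the leading term $\xi_1\in H^m$ of $\xi$ is the exotic class of \cite{gs}. It detects $\beta_1\in\pi_m(BSF)$.

\smallskip\noindent\textbf{(F3)} For a virtual bundle $A$ with Thom class $U_A$ in $\ell$-theory, write $\vartheta U_A=\fm(A)U_A$. For an actual bundle, $\vartheta\eu(A)=\fm(A)\eu(A)$. The class $\fm(A)$ reduces to the Wu class $q_1(A)$, which for complex $A$ is the sum of the $(p-1)$st powers of the Chern roots. The space $BSO$ is the product of $\Omega^\infty\Sigma^q\ell$ and a factor on which $J$ is trivial. On the first factor, $\fm$ is a homotopy equivalence.

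\section{Subgroups of $\Qd(p)$ and their cohomology}

\subsection{The subgroups}
We regard $G$ as the group of affine maps of $\F_p^2$ with determinant one. A Sylow subgroup $P$ consists of the maps
$$(x,y)\mapsto(x+by+c,\ y+a).$$
It has exponent $p$ and centre $Z=\{a=b=0\}$. Its maximal subgroups are $E_t=\{b=ta\}$ for $t\in\F_p$, and $E_\infty=\{a=0\}$. For $t\neq\infty$ the group $E_t$ acts simply transitively, and we call it \emph{regular}. The translation group is $V=E_0$.

A subgroup of order $p$ either acts freely on the plane or is conjugate to $U=\{a=c=0\}$, which fixes a line. The torus $T$ of matrices $\operatorname{diag}(s,s^{-1})$ multiplies $(a,b,c)$ by $(s^{-1},s^2,s)$.

\subsection{Ordinary cohomology}
Let $\Gamma=P\times_ZS^1$ and $\Sigma_t=S^1E_t\cong S^1\times\Z/p$. Write $\alpha,\beta\in H^2(\Gamma;\Z)$ for the characters $a,b$. Let $\Psi$ be the irreducible representation of dimension $p$ on which $S^1$ acts by scalars in the standard way. Put $\zeta=c_p(\Psi)$ and $\sigma=c_1(\Psi)$. The character $\sigma$ has kernel $P$.

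We have $H^*(\Sigma_t;\Z)=\Z[\tau,v]/(pv)$. Here $v=\alpha$ for $t\neq\infty$, $v=\beta$ for $t=\infty$, and
$$\zeta=\tau^p-v^{p-1}\tau,\qquad\sigma=p\tau,\qquad \cP^1\zeta=-v^{p-1}\zeta .$$
The Weyl group is generated by $\tau\mapsto\tau+v$. Let $\dot\tau,\dot v\in H^1(E_t)$ have Bocksteins $\tau,v$.

\begin{theorem}[{Leary \cite[Theorem 2]{leary}}]\label{leary}
The ring $H^*(\Gamma;\Z)$ lies in even degrees, and $H^{2i}(\Gamma;\Z)=\Z\eta_i\oplus\cT_i$. The torsion $\cT$ is the ideal $(\alpha,\beta)$ of $\F_p[\alpha,\beta,\zeta]/(\alpha^p\beta-\alpha\beta^p)$. One can take $\eta_{pf}=\zeta^f$, and $\eta_{pf+i}=\zeta^f\tr_{\Sigma_0}^\Gamma(\tau^i)$ for $0<i<p$.
\end{theorem}

Thus $g\in\cT$ is determined by its restrictions $g_t\in v\F_p[v,\zeta]$. If $a\geq p$, the coefficients of $v^a\zeta^f$ in the $g_t$ can be prescribed independently. By the double coset formula, if $y\in H^*(E_t)$ is Weyl invariant, then $\tr^P_{E_t}(\tau^{p-1}y)$ restricts to $-v^{p-1}y$ on $E_t$ and to zero on the other maximal subgroups. The same holds for $\Gamma$.

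Let $\pi_!$ be integration along the circle bundle $BP\to B\Gamma$. The Gysin sequence gives $H^{\rm even}(P;\Z)=H^*(\Gamma;\Z)/\sigma$ and $\pi_!\colon H^{\rm odd}(P;\Z)\cong\cT$. For $g\in\cT$, let $\mu(g)$ be the integral class with $\pi_!\mu(g)=g$. Let $\omega(g)\in H^{\rm odd}(\Gamma)$ be the class with Bockstein $g$; every odd class of $\Gamma$ has this form. On $E_t$,
\begin{equation}\label{omega}
\omega(g)=g_t\,\dot v/v,\qquad \mu(g)=g_t\,(\dot\tau-\tau\dot v/v).
\end{equation}
In particular $H^{\rm odd}(P;\Z)$ is detected on the $E_t$. So is $H^q(P;\Z)$, since $\eta_{p-1}$ has order $p$ there, and no non-zero form of degree $p-1$ vanishes on $p$ lines.

\subsection{Connective $K$-theory}

\begin{lemma}\label{detect}
\begin{enumerate}
\item The $\ell$-cohomology of $B\Gamma$, $B\Sigma_t$, $BP$ and $BE_t$ lies in even degrees, and $\ell^*(B\Sigma_t)\to\ell^*(BE_t)$ is onto.
\item Let $H$ be $G$ or $E_\infty$, and $y\in\ell^{2i}(BH)$. Suppose that $y$ vanishes on each subgroup of order $p$, and that its reduction vanishes in $H^*(E_t)$ for each $E_t\subseteq H$. Then $y=0$.
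\end{enumerate}
\end{lemma}
\begin{proof}
(1) The Atiyah--Hirzebruch spectral sequences for $\Gamma$ and $\Sigma_t$ collapse. So $\ell^*(B\Gamma)$ has no $v_1$-torsion and embeds in $\prod\ell^*(B\Sigma_t)$. Each factor is a power series ring in $\tau$ over the torsion-free ring $\ell^*(B\Z/p)$, and $\eu(\sigma)=p\tau+\cdots$ is not a zero divisor. Now use the Gysin sequence.

(2) We can replace $G$ by $P$. By Atiyah's theorem \cite{atiyah}, $y$ vanishes in periodic $K$-theory. That agrees with the connective theory in negative degrees, so a power of $v_1$ kills $y$. If $y\neq0$, take $z=v_1^ry\neq0$ with $v_1z=0$. Then $z$ is the boundary of a class $x\in H^{\rm odd}(H;\Z)$, and its reduction is a unit multiple of $Q_1x$. This reduction vanishes on each $E_t$. But $Q_1$ is injective on
$$H^{\rm odd}(E_t;\Z)=\F_p[\tau,v]\,(v\dot\tau-\tau\dot v),$$
since it sends the generator to $v\zeta$. Hence $x$ vanishes on each $E_t$. So $x=0$ and $z=0$, a contradiction.
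\end{proof}

\section{The $k$-invariants}\label{sec:k}

Let $\Pi$ be the complex permutation representation of $G$ on the plane, with Chern roots $x_r$ in $\ell$-theory. The reduced real permutation representation is orientable, since $G$ is generated by elements of order $p$. Let $\cE\in\ell^{n+1}(BG)$ be its Euler class. It vanishes on every intransitive subgroup. Put $h=e+1$ and
$$s_i=\frac1{p-1}\sum_rx_r^{i(p-1)},\qquad\Theta_1=\cE+s_1^h-p^{h-1}s_h,\qquad\Theta_2=c_{p(p-1)}(\Pi).$$
Write $\theta_i$ for the reduction of $\Theta_i$ to ordinary cohomology.

Let $C$ have order $p$. The Euler classes of its non-trivial characters differ by $(p-1)$st roots of unity in $\Z_p$, because $\pi_*\ell$ lies in degrees divisible by $q$. So they have a common $(p-1)$st power $w$, and their product is $-w$. For $i\geq1$ we have $\ell^{iq}(BC)=\Z_pw^i$. Counting orbits gives
\begin{equation}\label{cyclic}
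\begin{array}{llll}
C\text{ acting freely:}& s_i=pw^i,&\Theta_1=0,&\Theta_2=\eu(\Pi/\Pi^C)=(-w)^p,\\
C=U:& s_i=(p-1)w^i,&\Theta_1=c_0w^h,&\Theta_2=0,
\end{array}
\end{equation}
where $c_0\equiv(-1)^h\pmod p$.

On a regular $E_t$, the mod $p$ Chern roots are all the linear forms, and
$$\prod_r(X+x_r)=X^{p^2}-(\zeta^{p-1}+v^{p(p-1)})X^p+v^{p-1}\zeta^{p-1}X .$$
On $E_\infty$ we have $\Pi=W\oplus\C^p$, where $W$ contains each character that is non-trivial on $Z$ once. So in mod $p$ cohomology
\begin{equation}\label{ranktwo}
\begin{array}{llll}
t\neq\infty:& s_1=0,&\theta_1=\cE=\pm v^e\zeta^e,&\theta_2=-(\zeta^{p-1}+v^{p(p-1)}),\\
t=\infty:& s_1=-v^{p-1},&\theta_1=(-1)^hv^d,&\theta_2=\eu(W)=-\zeta^{p-1}.
\end{array}
\end{equation}
In both cases $\theta_1,\theta_2$ is a system of parameters.

\begin{proposition}\label{relations}
There is $\gamma\in\Z_p$ such that, in $\ell^*(BG)$,
$$\vartheta\Theta_1=\gamma s_1\Theta_1,\qquad\vartheta\Theta_2=\fm(\Pi)\Theta_2-\cE\Theta_1 .$$
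\end{proposition}
\begin{proof}
Define $\gamma$ by the equation $\vartheta w^h=\gamma(p-1)w^{h+1}$ on $BU$. Comparison with $\cP^1$ gives $\gamma\equiv h\pmod p$. We apply Lemma \ref{detect}. Both relations hold on subgroups of order $p$, by \eqref{cyclic} and (F3). On a regular $E_t$ they reduce to $\cP^1\theta_1=0$ and $\cP^1\theta_2=-\theta_1^2$, which follow from \eqref{ranktwo}. On $E_\infty$ they reduce to $\cP^1s_1^h=hs_1^{h+1}$ and $\cP^1\eu(W)=q_1(W)\eu(W)$, and these also hold.
\end{proof}

We now add components away from $p$. Let $\rho$ be the Brauer lift of the natural representation of $SL_2(p)$. On each subgroup of order prime to $p$, it is a fixed point free representation in $SU(2)$. The cohomological period of $SL_2(p)$ divides $2(p-1)$, hence divides $n+1$ and $m+1$. By Swan \cite{swan1}, there are finite-dimensional free $SL_2(p)$-complexes $S_1\simeq S^n$ and $S_2\simeq S^m$ whose Euler classes are, away from $p$, powers of $c_2(\rho)$. Let $G$ act on them through $SL_2(p)$.

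From now on $\theta_1$ and $\theta_2$ also denote the integral classes which equal the reductions of $\Theta_1,\Theta_2$ at $p$, and these Euler classes away from $p$.

\section{The finiteness obstruction}\label{sec:fin}

For $\theta\in H^{r+1}(H;\Z)$, let $C(\theta)$ be the fibre of $\theta\colon\Z\to\Z[r+1]$ in the derived category of $\Z H$. If $\theta=\eu(A)$, this is the chain complex of the sphere $S(A)$. Put
$$D_*=C(\theta_1)\otimes C(\theta_2).$$
The cohomology of every elementary abelian subgroup of $G$ is finite over $\theta_1,\theta_2$. Hence $D_*$ is a perfect complex of $\Z G$-modules \cite{bc}.

Let $\cS(H)$ be the bounded derived category of $\Z H$ modulo perfect complexes, which is the stable category of $\Z H$-lattices. An isomorphism $f$ in $\cS(H)$ is a fraction $s^{-1}t$ in which $s$ and $t$ have perfect cones. The class
$$o(f)=[\cone t]-[\cone s]\in\widetilde K_0(\Z H)$$
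is well defined. It is additive under composition and direct sum, and unchanged by even shifts.

\begin{lemma}\label{euler}
Let $A$ be a complex representation of $H$. If $\eu(A)$ acts invertibly on $L\in\cS(H)$, then $o(\eu(A)|L)=0$.
\end{lemma}
\begin{proof}
The cone is a shift of $L\otimes C_*(S(A))$. On an isotropy group $K$ of $S(A)$ the Euler class is zero, so $L|_K$ is perfect. Each cell $H/K\times D^i$ therefore contributes $(-1)^i\operatorname{Ind}_K^H[L|_K]$. The sum depends only on the class of $S(A)$ in the Burnside ring. That class is zero, since every fixed set has Euler characteristic zero.
\end{proof}

\begin{proposition}\label{finite}
$[D_*]=0$ in $\widetilde K_0(\Z G)$.
\end{proposition}
\begin{proof}
By Swan's induction theorem \cite{swan2}, we may restrict to a hyperelementary subgroup $H$. If $p^2\nmid|H|$, then one $\theta_i$ is a periodicity generator for $H$, so $C(\theta_i)$ is perfect. Then $D_*$ is an extension of $C(\theta_i)$ by an odd shift of it, and $[D_*]=0$.

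If $p^2$ divides $|H|$, then $H$ is $p$-hyperelementary and $H\cap V\neq1$. The normal cyclic $p'$-subgroup of $H$ centralizes $H\cap V$. It is trivial, because non-trivial $p'$-elements fix no non-zero vector. So it remains to treat $H=P$.

Put $a=\zeta^{p-1}$ and $b=\alpha^{p(p-1)}$. The ideal $\cT$ is detected on the $E_t$, so Theorem \ref{leary} and \eqref{ranktwo} give
$$\alpha\theta_1^2=\alpha^p\zeta^{p-1},\qquad\theta_2=r(a+b)$$
in $H^*(P;\Z)$, for an integer $r\equiv-1\pmod p$. Let $L=C(\theta_1)$. Since $\theta_1^2$ acts on $L$ as zero, so does $ab$. Since $D_*$ is perfect, $a+b$ acts invertibly on $L$ in $\cS(P)$. Hence $a(a+b)^{-1}$ is idempotent.

Idempotents split in $\cS(P)$. Indeed, every $\mathbb Q_pP$-module is defined over $\mathbb Q$, so $\cS(P)$ is equivalent to the stable category of $\Z_pP$-lattices. Thus $L=L_1\oplus L_2$, with $b=0$ on $L_1$ and $a=0$ on $L_2$, and
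$$\pm[D_*]=o(r|L)+o(a|L_1)+o(b|L_2).$$
The first term is $[L\otimes\Z/r]=[\Z/r]-[\Z/r]=0$. The other two vanish by Lemma \ref{euler}.
\end{proof}

The next lemma will be needed for surgery.

\begin{lemma}\label{half}
Let $H\subset G$ be $2$-hyperelementary. For $i=1$ or $i=2$, the complex $C(\theta_i)$ is equivalent over $\Z H$ to a finite free complex.
\end{lemma}
\begin{proof}
If $p\nmid|H|$ or $|H|=p$, one $\theta_i$ is the Euler class of a free representation. Otherwise $H$ is an extension of a non-trivial $2$-group by a group $C$ of order $p$, because a $p$-element commutes with no element of odd order prime to $p$. We may assume $-1\in H$, and then $C\subset V$ or $C\subset SL_2(p)$. So $H$ is conjugate into $U\rtimes R$ or $Z\rtimes R$, where $R$ is the Sylow $2$-subgroup of $T$. Let $I_C$ be the reduced permutation representation of $C\rtimes R$ on $C$.

For $U\rtimes R$, let $A$ be $h$ copies of $\chi\otimes I_U$, where $\chi$ is a faithful character of $R$. This representation is free. Its Euler class on $U$ is $(-w)^h=\theta_1$. On $R$ it contains every faithful character with the same even multiplicity, so its Euler class is $\eu(\chi)^d=c_2(\rho)^{d/2}=\theta_1$. Hence $C(\theta_1)=C_*(S(A))$.

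For $H=Z\rtimes R$, the object $\Z\in\cS(H)$ is the sum of a $2$-primary and a $p$-primary part. The first of these is $\Z[H/R]$. On it $\theta_2$ acts as the Euler class of a multiple of $\rho|_R$, inflated to $H$. On the second it acts as $\eu(pI_Z)$, by \eqref{cyclic}. Lemma \ref{euler} gives $[C(\theta_2)]=0$.
\end{proof}

\section{The homotopy type of the quotient}\label{sec:type}

\subsection{A fibration over $BG$}
Let $\mathbf A=\Sigma^{n+1}\ell\vee\Sigma^{m+1}\ell$. The matrix
$$\begin{pmatrix}\vartheta-\gamma s_1&0\\ \cE&\vartheta-\fm(\Pi)\end{pmatrix}$$
defines a map $\mathbf A\to\Sigma^q\mathbf A$ of constant families of spectra over $BG$. Let $\mathbf E$ be its fibre. The coefficients have positive degree, so over a point $\mathbf E$ is $\Sigma^{n+1}j\vee\Sigma^{m+1}j$.

By Proposition \ref{relations}, $(\Theta_1,\Theta_2)$ lifts to a section of $\Omega^\infty\mathbf E$. The lifts are permuted transitively by $\ell^{n+q}(BG)\oplus\ell^{m+q}(BG)$. Choose one, and let $B_p\to BG$ be the fibration of vertical paths from zero to this section. Its fibre is $\Omega^\infty\Sigma^nj\times\Omega^\infty\Sigma^mj$.

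Let $K\to BG$ be the fibration with fibre $K(\Z,n)\times K(\Z,m)$ and $k$-invariants $\theta_1,\theta_2$. Then $B_p$ maps to the fibrewise localization of $K$ at $p$. The Borel construction on $(S_1\times S_2)[1/p]$ maps to the fibrewise localization away from $p$. Both maps are fibrewise rational equivalences. Their pullback over the rationalization is a space $B$, with a map to $K$.

The universal cover $\widetilde B$ receives a map $g\colon S^n\times S^m\to\widetilde B$. It is an equivalence away from $p$, and is given by the unit of $j$ at $p$. By (F1), $\pi_i(g)=0$ for $i<N$, and $\pi_N(g)=\Z/p$ corresponds to $\iota_n\beta_1\in\pi_{N-1}(S^n)$.

Truncating the chains on the two factors of $\widetilde K$ gives a map $C_*(\widetilde B)\to D_*$ over $\Z G$. Its composite with $g$ is a homology isomorphism. So it is an isomorphism on $H_i$ for $i<N$, and is onto with kernel $\Z/p$ on $H_N$.

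\subsection{The finite complex}

\begin{theorem}\label{complex}
There is a finite free $G$-complex $X\simeq S^n\times S^m$ of dimension $N$, with an $(N-1)$-connected map $X/G\to B$, such that $C_*(X)\to D_*$ is an equivalence.
\end{theorem}
\begin{proof}
Choose a finite complex $B'$ of dimension $N-1$ and an $(N-1)$-connected map $B'\to B$. The cone of $C_*(\widetilde{B'})\to D_*$ is perfect. Its homology is a single lattice $Q$ in degree $N$, which is therefore projective. By Proposition \ref{finite}, we can make $Q$ free by wedging $B'$ with $(N-1)$-spheres. The map
$$\pi_N(B,B')=H_N(\widetilde B,\widetilde{B'})\to Q$$
is onto. Attach $N$-cells along lifts of a basis, and let $X$ be the universal cover of the result. Then $C_*(X)\simeq D_*$, and $H^*(X;\Z)$ is exterior on classes $x_n,x_m$ transgressing to $\theta_1,\theta_2$.

The restriction of $g$ to $S^n\vee S^m$ lifts to $X$, so $X\simeq(S^n\vee S^m)\cup_\phi e^N$. The class $\phi$ dies in $\widetilde B$. With the cup product, this gives
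$$\phi=\pm[\iota_n,\iota_m]+c\,\iota_n\beta_1,\qquad c\in\Z/p .$$
We must show that $c=0$. The complexes $X$ and $X/G$ satisfy Poincar\'e duality. By Atiyah duality, the Spivak fibration of $X$ restricts on $S^m$ to $\pm c\beta_1$. So $c$ is detected by $\xi_1\in H^m(X)$, and this class is pulled back from $X/Z$. But $\theta_1|_Z=0$ and $\theta_2|_Z\neq0$ by \eqref{cyclic}. Hence $x_m$ does not survive in the Serre spectral sequence for $Z$, and $H^m(X/Z)\to H^m(X)$ is zero. Thus $c=0$.
\end{proof}

By the arithmetic square, we can fix an equivalence $X\to S^n\times S^m$ which agrees away from $p$ with the $G$-map $X\to(S_1\times S_2)[1/p]$.

\section{The Spivak fibration at $p$}\label{sec:spivak}

In this section spectra, bundles and spherical fibrations are localized at $p$. Let $\nu$ be the Spivak fibration of $X/G$ or of any of its covers.

\begin{proposition}\label{orient}
The fibration $\nu$ is $\ell$-orientable, and hence is a $PL$ bundle.
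\end{proposition}
\begin{proof}
The classes $\Theta_i$ have preferred null-homotopies over $B_p$. These give maps $\ell/\Theta_i\to\ell^X$ of families of $\ell$-modules over $BG$. The product $\ell/\Theta_1\wedge_\ell\ell/\Theta_2\to\ell^X$ is an equivalence, since on a fibre it sends the four cells to $1,x_n,x_m,x_nx_m$. Projection to the top cell is a map $\ell^X\to\Sigma^{-N}\ell$. Its dual is an element of $\pi_N(\ell\wedge X_+)^{hG}$, and this group equals $\ell_N(X/G)$ because $X$ is finite and free. The element transfers to a fundamental class of $X$. So it is a fundamental class of $X/G$. Now apply Atiyah duality and (F2).
\end{proof}

For the rest of the section let $p\geq5$, and put $Y=X/P$. By (F2), $\nu=\nu_0+\xi$ over $Y$, with $\nu_0$ a vector bundle and $\xi\in\bF^m(Y)$. We will prove that $\xi=0$.

\subsection{The Wu class}
Put $u=-q_1(\nu)$ and $\nabla=\cP^1-u$. Then $\nabla$ is the action of $\cP^1$ on the Thom spectrum of $\nu$, and $-\nabla$ is adjoint to $\cP^1$ under Poincar\'e duality. We have $H^i(Y)=H^i(P)$ for $i\leq n$, and the kernel of $H^{n+1}(P)\to H^{n+1}(Y)$ is spanned by $\theta_1$. The class $u=-q_1(\nu_0)$ is integral, so it extends to $\Gamma$.

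\begin{lemma}\label{regular}
For regular $E_t$, the spaces $X/E_t$ and $X/V$ are homotopy equivalent at $p$.
\end{lemma}
\begin{proof}
The permutation $(x,y)\mapsto(x+ty^2/2,\,y)$ is even, normalizes $P$ and conjugates $V$ to $E_t$. So the resulting automorphism of $P$ fixes all the classes used to define $B_p$. Since $\ell^{\rm odd}(BP)=0$, it preserves $B_p|_{BP}$. Twisting $X$ by it gives a second free $P$-complex $X'$, with a map $X'/P\to B_p|_{BP}$.

The homotopy fibre of $X\to\widetilde B$ is $(N-2)$-connected, with $\pi_{N-1}=\Z/p$. So the only obstruction to lifting this map to the fibrewise localization of $Y$ lies in $H^N(X'/P)$. That group restricts to zero on the $p$-fold cover $X'/V$. A lift over $X'/V$ preserves $x_n$ and $x_m$, so it is an equivalence at $p$.
\end{proof}

The group $H^q(V)$ has no non-zero $SL_2(p)$-invariants. So $u$ vanishes on $V$, and hence on every regular $E_t$. On $E_\infty$, the algebra $H^*(X/E_\infty)=H^*(E_\infty)/(\theta_1,\theta_2)$ is the same as for the linear action on $S(d\beta)\times S(W)$, including its Steenrod operations. Hence
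$$u|_{E_\infty}=q_1(d\beta\oplus W)=(d+1)v^{p-1}=-e\,v^{p-1}.$$

Let $g=v^a\zeta^f$ have degree $2i$ on $E_t$. Put $\kappa=i-f$ if $t\neq\infty$, and $\kappa=i-f+e$ if $t=\infty$. From \eqref{omega} we get, on $E_t$,
\begin{equation}\label{nabla}
\begin{gathered}
\nabla g=\kappa\,v^{p-1}g,\qquad\nabla\omega(g)=(\kappa-1)\,\omega(v^{p-1}g),\\
\nabla\mu(g)=\kappa\,\mu(v^{p-1}g)-\omega(\zeta g).
\end{gathered}
\end{equation}

\subsection{The first obstruction}

\begin{lemma}\label{onV}
The class $\xi_1$ vanishes on $X/E_t$ for every regular $E_t$.
\end{lemma}
\begin{proof}
By Lemma \ref{regular} it is enough to treat $V$. The functional $\phi(y)=\la\xi_1y,[X/V]\ra$ on $H^n(V)$ is $SL_2(p)$-invariant. It kills the image of $\cP^1$, since $\cP^1\xi_1=0$ and $u|_V=0$. Identify $H^n(V)$ with the $V^*$-valued forms on $V$ of degree $d-1$. Let $\Delta=x^py-xy^p$.

Suppose $\phi\neq0$, and take the largest $i$ such that $\phi$ is non-zero on multiples of $\Delta^i$. We get a non-zero invariant functional on forms of degree $r=(e-i)(p+1)-1\geq p$, modulo $\Delta$. These are exactly the homogeneous functions $V-\{0\}\to V^*$ of degree $r$. So the functional is $f\mapsto\sum_z\la f(z),c(z)\ra$, for an equivariant map $c\colon V-\{0\}\to V$ which is homogeneous of degree $-r$.

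Equivariance forces $c(z)$ to be a fixed multiple of $z$. Hence $r\equiv-1\pmod{p-1}$, which gives $i=0$. Thus $\phi$ is a non-zero multiple of $f\mapsto\sum_z\la f(z),z\ra$.

Now take $f=x^{(e-1)(p-1)}y^{p-2}\dot y$, of polynomial degree $d-p$. As a function on $V$, the form $\cP^1f$ equals $(d-p)f=ef$. Since $e\geq2$, we have $\sum_z\la f(z),z\ra=1$. So $\phi(\cP^1f)\neq0$, a contradiction.
\end{proof}

\begin{proposition}\label{first}
$\xi_1=0$ in $H^m(Y)$.
\end{proposition}
\begin{proof}
Consider the functional $\phi(y)=\la\xi_1y,[Y]\ra$ on $H^n(P)$. It is $T$-invariant and kills the image of $\nabla$. By Lemma \ref{onV}, it kills transfers from the regular subgroups.

We have $d-1=pe+(e-1)$. By the Gysin sequence, $H^n(P)$ is spanned by the $\omega(g)$ with $g\in\cT_d$, the $\mu(g)$ with $g\in\cT_{d-1}$, and $\tr_V^P(\dot\tau\tau^{e-1}\zeta^e)$. The last class restricts to zero on all $E_t$, and $\phi$ kills it. So $\phi(y)$ depends only on the restrictions of $y$, and we can use \eqref{nabla}.

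Let $g$ be a multiple of $\zeta^f$ with $f<e$, homogeneous in $\zeta$. Its exponent of $v$ is at least $p$. So the components of $\omega(g)$ and $\mu(g)$ on regular subgroups are restrictions of transfers. Let $\omega_f$ and $\mu_f$ be the classes supported on $E_\infty$.

Apply \eqref{nabla} to $\omega(\zeta^f\beta^a)\in H^{n-q}(P)$. The coefficient at $\infty$ is $-1-f\neq0$, so $\phi(\omega_f)=0$. Next apply it to $\mu(\zeta^fF)\in H^{n-q}(P)$, where $F$ is a form in $\alpha,\beta$. The coefficient at $\infty$ is again $-1-f$. For $f<e-1$ this gives $\phi(\mu_f)=0$. For $f=e-1$ it gives
$$\phi(\omega(\zeta^eF))=-e\,F(0,1)\,\phi(\mu_{e-1})\qquad(\deg F=e).$$

Therefore $\phi$ is determined by its values on $\omega(\zeta^e\beta^e)$ and on $\mu(\zeta^e\alpha^{e-1-i}\beta^i)$ for $0\leq i<e$. The torus $T$ acts on the restrictions of these classes with weights $3e$ and $3i+2$. None of these is divisible by $p-1$, since $3i+2<2(p-1)$, and $3i+2=p-1$ would imply $3\mid p$. Hence $\phi=0$.
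\end{proof}

\subsection{The kernel of $\nabla$}
Put $k=n+1-q=2e(p-1)$, so that $k/2>p$. Let $A$ be the representation of $\Gamma$ which is the sum of the characters $\beta-t\alpha$, for $t\in\F_p$, and $k/2-p$ further copies of $\beta$. The class $x_0=\eu(A)\in H^k(\Gamma)$ is zero on the regular subgroups and equals $v^{k/2}$ on $E_\infty$.

\begin{lemma}\label{kernel}
If $x\in H^k(Y)$ and $\nabla x=0$, then $x$ is a multiple of $x_0$.
\end{lemma}
\begin{proof}
In $H^*(P)$, the class $\nabla x$ is a multiple of $\theta_1$, which comes from $\Gamma$. So $\pi_!x=\omega(g)$ satisfies $\nabla\omega(g)=0$. In this degree $f<e$, and $\kappa=e+1-f$ for $t\neq\infty$, while $\kappa=-f$ for $t=\infty$. Thus $\kappa\neq1$, and $g=0$.

It follows that $x=c\,\eta_{k/2}+g'$ with $g'\in\cT$. Here $k/2=p(e-1)+(e+1)$ and $e+1<p-1$, so $\eta_{k/2}$ vanishes on all $E_t$. Since $\nabla g'$ has no term in $\zeta^e$, we get $\nabla x=0$ in $H^*(P)$. Now $\kappa=0$ only for $t=\infty$ and $f=0$. So $g'$ is a multiple of $x_0$, and $\nabla g'=0$.

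Finally, $\nabla$ commutes with transfer, so $\nabla\eta_{k/2}\equiv(e+1)\eta_d$ modulo $\cT$. The map $H^{2d}(\Gamma)\to H^{2d}(P)$ is injective, because $\sigma\cT=0$ and $\sigma\eta_{d-1}=p\eta_d$. Hence $c=0$.
\end{proof}

\subsection{A mapping torus}
The fibration $B_p$ need not extend over $B\Gamma$. It does extend after pulling back to a circle bundle. Let $L_P\to BP$ and $\varrho\colon L_\Gamma\to B\Gamma$ be the unit circle bundles of the character $\alpha$. They are the mapping tori of a Weyl generator acting on $BE_\infty$ and on $B\Sigma_\infty$.

\begin{lemma}\label{extend}
The pullback of $B_p$ to $L_P$ extends to a fibration $B^\circ\to L_\Gamma$. It is built in the same way, from classes whose mod $p$ reductions on $\Sigma_\infty$ are unit multiples of $v^d$ and $\zeta^{p-1}$.
\end{lemma}
\begin{proof}
By Lemma \ref{detect} and the Wang sequence, the even $\ell$-cohomology of each mapping torus consists of the Weyl invariants. The odd part consists of the coinvariants. In particular $\ell^{\rm odd}(L_\Gamma)\to\ell^{\rm odd}(L_P)$ is onto.

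Write $v$ also for the $\ell$-theory Euler class of $\beta$. On $E_\infty$ we have $\cE=0$, $\Theta_2=\eu(W)$ and $\fm(\Pi)=\fm(W)$. Lemma \ref{detect} and \eqref{cyclic} also give
$$\Theta_1=c_0v^d,\qquad s_1=(p-1)v^{p-1}+\tr_Z^{E_\infty}(w).$$
The representation $W$ extends to $\Gamma$, as a sum of $p-1$ irreducible representations. The transfer extends to $\tr_{S^1}^{\Sigma_\infty}(\tau^{p-1})$, which is Weyl invariant and is killed by $v$. So all the classes extend to $L_\Gamma$, and both relations of Proposition \ref{relations} hold there. By the surjectivity in odd degrees, our chosen lift to $\mathbf E$ extends as well.
\end{proof}

\begin{lemma}\label{cohomotopy}
There are a virtual bundle $\lambda$ of rank zero over $B\Gamma$, with $q_1(\lambda)|_P=-u$, and a stable map $Y^\lambda\to S^k$ which pulls the generator back to $x_0U_\lambda$.
\end{lemma}
\begin{proof}
By (F3) we can choose $\lambda$ with
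$$\fm(\lambda)=\fm(-A)+\sum_{t\neq\infty}c_t\tr_{\Sigma_t}^\Gamma(\tau^{p-1})$$
for any integers $c_t$. On $E_\infty$ we then have $q_1(\lambda)=e\,v^{p-1}=-u$. Choose the $c_t$ so that $q_1(\lambda)$ vanishes on each regular $E_t$. Since $H^q(P;\Z)$ is detected on the $E_t$, we get $q_1(\lambda)|_P=-u$.

The $\ell$-theory class $\eu(A)$ vanishes on each $\Sigma_t$ with $t\neq\infty$, so it annihilates the transfers. Hence $\vartheta(\eu(A)U_\lambda)=0$, as is the case for $\lambda=-A$. So $\eu(A)U_\lambda$ lifts to $j^k(B\Gamma^\lambda)$. By (F1), the obstruction to lifting further to the sphere gives a class $O\in\bF^{k+m}(B\Gamma^\lambda)$. Since $\dim Y=N=k+m+q-1$, it is enough to show that $O$ vanishes on $Y$.

For the Thom spectrum of $\lambda$ over any space mapping to $B\Gamma$, we have an exact sequence
\begin{equation}\label{exact}
H^{i-1}\xrightarrow{\ \nabla\ }H^{i+q-1}\longrightarrow\bF^i\longrightarrow H^i\xrightarrow{\ \nabla\ }H^{i+q}.
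\end{equation}
For $t\neq\infty$, the $j$-class vanishes on $\Sigma_t$, because $\ell^{\rm odd}(B\Sigma_t)=0$. So the leading term of $O$ is a class $\omega(g)$ supported at $\infty$ and killed by $\nabla$. In this degree $\kappa=-f$ and $f<2p-1$. By \eqref{nabla}, the leading term is a multiple of $\omega(x_0\zeta^{p-1})$.

Put $y=\dot v\,v^{k/2-p}\tau^{p-1}\zeta^{p-1}\in H^*(\Sigma_\infty)$, and let $\partial$ be the Wang boundary map to $H^{*+1}(L_\Gamma)$. Then
$$\varrho_!\partial y=\pm\tr_{\Sigma_\infty}^\Gamma y=\mp\,\omega(x_0\zeta^{p-1}),\qquad\nabla y=-\dot v\,v^{k/2-p}\tau^{p-2}\zeta^p .$$
The forms of degree $p-1$ in $\tau,v$ are a free module of rank one over the Weyl group. So $v\tau^{p-2}$ is zero in the coinvariants, and $\nabla\partial y=0$. Lift $\partial y$ to a class $O'\in\bF^{k+m+1}(L_\Gamma^\lambda)$.

By \eqref{exact}, $O$ differs from a multiple of the circle transfer $\varrho_!O'$ by the image of a class in $H^N(\Gamma)$. Such a class vanishes on $Y$, because $[Y]$ maps to a torsion element of the torsion-free group $H_N(\Gamma;\Z)$. The circle bundle of $\alpha$ over $Y$ maps to $B^\circ$. So by naturality of the transfer, it remains to show that $O'$ vanishes on $B^\circ$.

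The class $\partial y$ is a multiple of $\theta_2$, so it dies on $B^\circ$. Thus $O'$ pulls back to the image of some $z\in H^{N+1}(B^\circ)$. Over the $1$-skeleton of $L_\Gamma$ the class $O'$ is zero. The total space there has $H^{N+1-q}=0$, because the fibre has no cohomology strictly between degrees $m$ and $N$. By \eqref{exact}, $z$ vanishes over the $1$-skeleton.

So $z$ has Serre filtration at least two, and involves only fibre degrees less than $N$. In those degrees the chains on the fibre agree with $C(\theta_1)\otimes C(\theta_2)$. Hence $z$ comes from the degree $N+1$ hypercohomology of $L_\Gamma$ with coefficients in the dual of this complex. Over $B\Sigma_\infty$ the hypercohomology is $H^*(\Sigma_\infty)/(v^d,\zeta^{p-1})$, which vanishes above degree $N-1$. The Wang sequence now gives $z=0$.
\end{proof}

\subsection{The second obstruction}

\begin{theorem}\label{vector}
If $p\geq5$, the Spivak fibration of $Y$ is a vector bundle at $p$.
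\end{theorem}
\begin{proof}
By Proposition \ref{first}, $\xi$ is the image of a class $\xi_2\in H^{m+q-1}(Y)$. We must show that $\xi_2$ lies in the image of $\cP^1$. By duality and Lemma \ref{kernel}, it is enough to prove $\la\xi_2x_0,[Y]\ra=0$.

Let $\bM$ be the Thom spectrum of $\Omega^\infty\Sigma^{2q}\ell\to BSO$. Below degree $(p+3)q$ this space agrees with $\Omega^\infty\Sigma^{2q}BP$. So in that range its homology is free and lies in degrees divisible by $q$ \cite{wilson}. In the Atiyah--Hirzebruch spectral sequence for $\pi_*\bM$, the element $\alpha_1\beta_1$ on the bottom cell could only be killed by $\beta_1$ on a $q$-cell. There is no $q$-cell, so $\alpha_1\beta_1\neq0$ in $\pi_*\bM$.

The component of $\nu_0-\lambda$ in $\Omega^\infty\Sigma^q\ell$ has one obstruction to lifting to $\Omega^\infty\Sigma^{2q}\ell$. It lies in $H^q(P;\Z)$, and reduces to a unit multiple of $q_1(\nu_0-\lambda)=0$. So it vanishes, and $\nu_0-\lambda$ is $\bM$-orientable by (F3). Lemma \ref{cohomotopy} then gives a class in $\bM^k(Y^{\nu_0})$ which reduces to $x_0U_{\nu_0}$.

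Put $r=m+q-3$. The fibration $\xi$ has a Thom class for the truncated sphere $\tau_{\leq r}\mathbb S$. The obstruction to lifting it one stage further is $\pm\xi_2\cdot\alpha_1\beta_1$. Multiply this Thom class by our $\bM$-class, and restrict along the degree one map $S^N\to Y^\nu$. The result is an element of $\pi_{r+2}(\bM\wedge\tau_{\leq r}\mathbb S)$. Its boundary in $\pi_{r+1}(\bM\wedge\tau_{>r}\mathbb S)=\pi_{r+1}\mathbb S$ is $\pm\la\xi_2x_0,[Y]\ra\,\alpha_1\beta_1$. A boundary maps to zero in $\pi_{r+1}\bM$, so the coefficient is zero.
\end{proof}

\section{Surgery on the quotient}\label{sec:surgery}

We work in the smooth category if $p\geq5$. If $p=3$, read $PL$ for $O$ and for ``smooth''.

\subsection{The normal invariant}
Let $H\subset G$ have order prime to $p$. Then $S_1$ and $S_2$ are $H$-equivalent to the unit spheres in multiples of $\rho$. These equivalences have degree one, and are unique up to $H$-homotopy. Localization at $p$ does not distinguish $X/H$ from $X$. So the arithmetic square promotes our fixed equivalence $X\to S^n\times S^m$ to an $H$-equivalence with the linear action. This gives $X/H$ a normal invariant $t_H$.

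The $t_H$ are compatible with inclusions. Away from $p$ they are also compatible with conjugation in $G$, since conjugation preserves $\rho$ and so is realized by linear isometries.

\begin{proposition}\label{normal}
There is a smooth normal invariant $t$ of $X/G$ with these properties.
\begin{enumerate}
\item Its pullback to $X\simeq S^n\times S^m$ is the standard one.
\item For each $2$-subgroup $R$, its pullback to $X/R$ has zero surgery obstruction.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $F/O$ is an infinite loop space, the obstruction to reducing the Spivak fibration can be tested at each prime on a Sylow cover. At $p$ it vanishes by Theorem \ref{vector}, or by Proposition \ref{orient} if $p=3$. At the other primes the Sylow covers are homotopy equivalent to manifolds. So a normal invariant $t$ exists.

The group $[X/G,F/O]$ is finite, because $n,m$ are odd and $N\equiv2\pmod4$. We adjust $t$ one prime at a time. For a Sylow $r$-subgroup $R$ with $r\neq p$, the $r$-primary part of $t_R-t|_R$ is a stable element. It is therefore restricted from $X/G$, and we can arrange that it is zero.

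At $p$, the group $[X,F/O]$ vanishes, since (F2) shows that $\pi_i(F/O)_{(p)}=0$ for $i=n,m,N$. This proves (1).

For a $2$-subgroup $R$, the invariant $t|_R$ agrees at $2$ with $t_R$, which comes from a manifold structure. So its surgery obstruction has odd order. The surgery groups of a finite group have no odd torsion \cite{wall6}, and (2) follows.
\end{proof}

\subsection{The surgery obstruction}
Let $\operatorname{As}\colon H_*(BH;\mathbb L_\bullet)\to L^h_*(\Z H)$ be the assembly map. We use Weiss's visible $L$-theory \cite{weiss}, \cite[\S\S9, 15]{ranicki}. A visible structure on a finite free $\Z H$-complex $C$ is an element of
$$VQ^N(C)=H_N\big(((C\otimes_\Z C)^{h\Z/2})_{hH}\big).$$
A finite Poincar\'e complex has a visible signature in $VL^N(\Z H)$. For a closed manifold, this signature lies in the image of symmetric assembly. The symmetrization of a surgery obstruction is the difference of the two signatures. Weiss's theorem says that the quadratic and symmetric assembly maps form a homotopy cartesian square. Consequently, if the target of a normal map has visible signature zero, the surgery obstruction lies in the image of $\operatorname{As}$.

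\begin{lemma}\label{visible}
If $H\subset G$ is $2$-hyperelementary, then $X/H$ has visible signature zero.
\end{lemma}
\begin{proof}
Let $C=C(\theta_i)$ be the finite free complex of Lemma \ref{half}. We claim that the projection $C_*(X)\simeq D_*\to C$ sends the visible structure to zero in $VQ^N(C)$.

Away from $p$, the projection is induced by the map of spaces $X\to S_i[1/p]$. The image of the structure then factors through $H_N(S_i/H)[1/p]=0$.

At $p$, the group $VQ^N(C)$ consists of the invariants of the interchange map on $H_N((C\otimes C)_{hH})$. We may pass to a Sylow $p$-subgroup $H_p$, of order $1$ or $p$. Then $(C\otimes C)_{hH_p}$ is the chain complex of $(S^r\times S^r)/H_p$ for a free linear action, where $r$ is $n$ or $m$. By duality the group in question is $H^{2r-N}$ of this manifold. It is zero for $r=n$, and is $H^{m-n}(H_p;\Z)$ for $r=m$. The interchange fixes this group and reverses the orientation. So it acts on $H_N$ by $-1$, and the claim follows.

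Thus $C_*(X)\to C$ is a visible pair. Its duality map is an equivalence, because cap product with $[X]$ takes $H^*(C)$ isomorphically onto the kernel of $H_*(X)\to H_*(C)$. So the pair is a null-cobordism.
\end{proof}

\begin{proof}[The proof of Theorem A]
Take the complex $X$ of Theorem \ref{complex} and the normal invariant $t$ of Proposition \ref{normal}. The group $L^h_N(\Z G)$ is finitely generated and has no odd torsion. By Dress's induction theorem \cite{dress}, it is detected at $2$ by restriction to the $2$-hyperelementary subgroups.

Let $H$ be such a subgroup, with Sylow $2$-subgroup $R$. By Lemma \ref{visible}, the surgery obstruction over $H$ has the form $\operatorname{As}(z)$. Assembly commutes with induction and transfer, and $\mathbb L_\bullet$ is a product of Eilenberg--Mac\,Lane spectra at $2$. Hence, at $2$, inducing the obstruction over $R$ back to $H$ gives $[H:R]\operatorname{As}(z)$; compare \cite{wallf}. The obstruction over $R$ is zero by Proposition \ref{normal}. So the obstruction over $H$ is zero at $2$, and therefore the obstruction over $G$ is zero.

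Since $N\geq5$, surgery \cite{wallbook} gives a closed smooth manifold homotopy equivalent to $X/G$, with normal invariant $t$. The group $G$ acts freely and smoothly on its universal cover $M$. The homotopy equivalence $M\to S^n\times S^m$ has trivial normal invariant, by Proposition \ref{normal}, and $L_{N+1}(\Z)=0$. So $M$ is diffeomorphic to $S^n\times S^m$. For $p=3$ the same argument gives a $PL$ homeomorphism.
\end{proof}

\begin{thebibliography}{99}

\bibitem{adu} A.~Adem, J.~F. Davis and \"O.~\"Unl\"u, \emph{Fixity and free group actions on products of spheres}, Comment. Math. Helv. \textbf{79} (2004), 758--778.

\bibitem{as} A.~Adem and J.~H. Smith, \emph{Periodic complexes and group actions}, Ann. of Math. \textbf{154} (2001), 407--435.

\bibitem{atiyah} M.~F. Atiyah, \emph{Characters and cohomology of finite groups}, Publ. Math. IH\'ES \textbf{9} (1961), 23--64.

\bibitem{bc} D.~J. Benson and J.~F. Carlson, \emph{Complexity and multiple complexes}, Math. Z. \textbf{195} (1987), 221--238.

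\bibitem{conner} P.~E. Conner, \emph{On the action of a finite group on $S^n\times S^n$}, Ann. of Math. \textbf{66} (1957), 586--588.

\bibitem{dress} A.~Dress, \emph{Induction and structure theorems for orthogonal representations of finite groups}, Ann. of Math. \textbf{102} (1975), 291--325.

\bibitem{gs} S.~Gitler and J.~D. Stasheff, \emph{The first exotic class of $BF$}, Topology \textbf{4} (1965), 257--266.

\bibitem{hu} I.~Hambleton and \"O.~\"Unl\"u, \emph{Free actions of finite groups on $S^n\times S^n$}, arXiv:0706.0790.

\bibitem{hy} I.~Hambleton and E.~Yal\c{c}\i n, \emph{Equivariant CW-complexes homotopy equivalent to spheres: a survey}, arXiv:2605.02760.

\bibitem{heller} A.~Heller, \emph{A note on spaces with operators}, Illinois J. Math. \textbf{3} (1959), 98--100.

\bibitem{jackson} M.~A. Jackson, \emph{$\Qd(p)$-free rank two finite groups act freely on a homotopy product of two spheres}, J. Pure Appl. Algebra \textbf{208} (2007), 821--831.

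\bibitem{leary} I.~J. Leary, \emph{The integral cohomology rings of some $p$-groups}, Math. Proc. Cambridge Philos. Soc. \textbf{110} (1991), 25--32.

\bibitem{mm} I.~Madsen and R.~J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Studies 92, 1979.

\bibitem{mtw} I.~Madsen, C.~B. Thomas and C.~T.~C. Wall, \emph{The topological spherical space form problem II}, Topology \textbf{15} (1976), 375--382.

\bibitem{may} J.~P. May, \emph{$E_\infty$ ring spaces and $E_\infty$ ring spectra}, Lecture Notes in Math. 577, Springer, 1977.

\bibitem{oy} C.~Okay and E.~Yal\c{c}\i n, \emph{Dimension functions for spherical fibrations}, arXiv:1710.07315.

\bibitem{ranicki} A.~Ranicki, \emph{Algebraic $L$-theory and topological manifolds}, Cambridge University Press, 1992.

\bibitem{ravenel} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, AMS Chelsea, 2004.

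\bibitem{swan1} R.~G. Swan, \emph{Periodic resolutions for finite groups}, Ann. of Math. \textbf{72} (1960), 267--291.

\bibitem{swan2} R.~G. Swan, \emph{Induced representations and projective modules}, Ann. of Math. \textbf{71} (1960), 552--578.

\bibitem{unlu} \"O.~\"Unl\"u, \emph{Constructions of free group actions on products of spheres}, Ph.D. thesis, University of Wisconsin, 2004.

\bibitem{uy} \"O.~\"Unl\"u and E.~Yal\c{c}\i n, \emph{Fusion systems and constructing free actions on products of spheres}, arXiv:1006.5797.

\bibitem{wall6} C.~T.~C. Wall, \emph{Classification of Hermitian forms VI: group rings}, Ann. of Math. \textbf{103} (1976), 1--80.

\bibitem{wallf} C.~T.~C. Wall, \emph{Formulae for surgery obstructions}, Topology \textbf{15} (1976), 189--210.

\bibitem{wallbook} C.~T.~C. Wall, \emph{Surgery on compact manifolds}, second ed., Amer. Math. Soc., 1999.

\bibitem{weiss} M.~Weiss, \emph{Visible $L$-theory}, Forum Math. \textbf{4} (1992), 465--498.

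\bibitem{wilson} W.~S. Wilson, \emph{The $\Omega$-spectrum for Brown--Peterson cohomology I}, Comment. Math. Helv. \textbf{48} (1973), 45--55.

\end{thebibliography}
\end{document}
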